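# Standing gravity waves with a moving shoreline

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional water waves under gravity, without surface tension, in a basin whose bottom leaves the water at two beaches of slope less than 45°. We construct small time-periodic solutions of the full Euler equations, with free contact points and free contact angles. In every smooth strictly convex basin they bifurcate from a dense set of water levels. In a generic basin the same holds for each linear mode separately. The proof combines a resolvent estimate at the corners, a reduction to constant coefficients, and a Nash–Moser scheme.

## 1. Introduction

The subject of this paper is the free oscillation of an ideal fluid in a canal with sloping banks. The main results (Theorems 2.2 and 2.3) give time-periodic solutions of the nonlinear free boundary problem near the linear sloshing modes. We first describe the background.

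**Sloshing with beaches.** The linear problem goes back to Kirchhoff and Greenhill; see [12, Ch. IX]. Its nonlinear theory is largely formal or numerical [8]. Exact periodic motions with a moving shoreline are known for the shallow water model, by Carrier–Greenspan [5] and Thacker [20].

For the Euler equations, standing gravity waves were constructed by Plotnikov–Toland [19] in finite depth and by Iooss–Plotnikov–Toland [9] in infinite depth. Alazard–Baldi [1] treated surface tension. Quasi-periodic standing waves are due to Berti–Montalto [4] and Baldi–Berti–Haus–Montalto [2]; see the survey [3]. These waves are periodic in space. They describe a tank with vertical walls, which the surface always meets at a right angle.

Much less is known when the bottom emerges. Without surface tension, de Poyferré [6] proved a priori estimates for small contact angles. With surface tension, Ming–Wang [16] proved local well-posedness for acute angles. To our knowledge, no nontrivial periodic solution with beaches has been constructed for the irrotational two-dimensional problem.

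**Small divisors.** The following informal picture explains the difficulty; it is not used in the proofs. Let the surface have width one, and let $\lambda$ be the eigenvalue of the bifurcating mode. The $l$-th time harmonic has wave number $\lambda l^2$. At each beach it is reflected with a phase that depends on the contact angle. In a wave of amplitude $\varepsilon$ this angle oscillates. A crossing followed by a reflection therefore acts on functions of $t$ like
$$e^{i\varepsilon a(t)}e^{i\lambda\partial_t^2}.$$
This is the propagator of the quantum kicked rotor. The kick does not decay with $l$. It therefore cannot be absorbed by divisors that tend to zero, as the smoothing remainders are in [1, 9, 19].

**Main result.** We keep a nonlinear version of $\lambda/\pi$ exactly rational, by letting both the frequency and the volume of water depend on the amplitude. The divisors then stay away from zero. We obtain a periodic solution for every small amplitude, under a spectral condition on the water level. We then verify this condition at a dense set of levels in every strictly convex basin, including the circular and the parabolic canal.

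Several tools are borrowed. Rational parameters were used by Plotnikov [18] for three-dimensional travelling waves. The linearized equation is written in Alinhac's good unknown, as in Lannes [13]. Reductions to constant coefficients for standing waves appear in [1, 9, 19]; in [1] the factor $\exp(i\beta(t,x)|D_x|^{1/2})$ plays a role similar to that of our $x$-dependent shift of time. We also use Mourre's differential inequality [17], Zehnder's approximate inverses [21], the rescaling of Crandall–Rabinowitz [7], and the eigenvalue asymptotics of Levitin–Parnovski–Polterovich–Sher [14]. The new work concerns the corners. We find norms in which the motion of the contact angles is a small perturbation, uniformly in $l$.

Section 2 states the results. Section 3 studies the Dirichlet–Neumann operator, and Section 4 sets up the bifurcation problem. Sections 5–7 invert the linearized operator. Section 8 contains the iteration, and Section 9 verifies the spectral condition.

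## 2. The equation and main result

We identify the plane with $\mathbb C\ni X+iY$ and write $v\cdot w=\operatorname{Re}(\bar vw)$. The bottom is the graph of $b\in C^\infty([-1,1])$. The fluid domain $\Omega(t)$ lies between the bottom and a curve $S(t)$ whose endpoints are on the bottom. With gravity $\mathsf g>0$, the equations are
$$
\begin{cases}
\Delta\Phi=0\ \text{ in }\Omega(t),\qquad \partial_n\Phi=0\ \text{ on the bottom},\\
S(t)\text{ is transported by }\nabla\Phi,\\
\Phi_t+\tfrac12|\nabla\Phi|^2+\mathsf gY\ \text{ is constant along }S(t).
\end{cases}\tag{2.1}
$$

**Linear modes.** A level $h$ is *regular* if $\{b\le h\}=[X_0,X_1]\subset(-1,1)$, if $b<h$ on $(X_0,X_1)$, and if the angles
$$\theta_0=-\arctan b'(X_0),\qquad\theta_1=\arctan b'(X_1)$$
belong to $(0,\pi/4)$. Put $L=X_1-X_0$ and $\Omega_h=\{b(X)<Y<h\}$. The flat surface is parametrized by $z^h(x)=X_0+Lx+ih$, $x\in[0,1]$.

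Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of
$$\Delta\Phi=0\text{ in }\Omega_h,\qquad\partial_n\Phi=0\text{ on the bottom},\qquad\Phi_Y=\lambda_k\Phi\text{ on }Y=h,$$
and put $\Lambda_k(h)=L\lambda_k$. By [14, Theorem 1.1], for acute angles and walls that are $C^1$ near the corners,
$$
\frac{\Lambda_k}\pi=k+\vartheta+r_k,\qquad \vartheta=\frac12-\frac\pi8\Big(\frac1{\theta_0}+\frac1{\theta_1}\Big),\qquad r_k\to0 .\tag{2.2}
$$
If the walls are straight near the corners, the same theorem gives $r_k=O(k^{1-\pi/(2\max\theta_\iota)})$. For our angles this is $o(1/k)$.

### 2.1 Main result

**Definition 2.1.** A regular level $h_0$ is *admissible for the mode* $j\ge1$ if

- (H1) $\Lambda_j(h_0)$ is simple and $\Lambda_j'(h_0)\neq0$;
- (H2) $\inf\{|l^2\Lambda_j(h_0)-\Lambda_k(h_0)|:l\ge2,\ k\ge0\}>0$.

**Theorem 2.2.** *Let $h_0$ be admissible for the mode $j$, and let $e(x)$ be the corresponding eigenfunction on the surface. There is $\alpha>0$ with the following property. For every integer $r\ge2$ there is $\varepsilon_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$, problem (2.1) has a solution of period $2\pi/\omega$. Its surface particles are $z(\omega t,x)$, where $z\in C^r(\mathbb T;C^{3,\alpha}[0,1])$ is even in $t$. Its area is that of $\Omega_h$, and*
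$$
z=z^{h_0}+\varepsilon\cos t\,\Big(\frac{e_x}{\Lambda_j}+ie\Big)+O(\varepsilon^2),\quad
\omega^2=\mathsf g\lambda_j(h_0)+O(\varepsilon^2),\quad h=h_0+O(\varepsilon^2).
$$

**Theorem 2.3.** *(a) Let $b''>0$. Every open interval of regular levels contains, for each sufficiently large $j$, a level admissible for the mode $j$.*

*(b) For $b$ in a residual subset of $C^\infty([-1,1])$, and for every $j\ge1$, the levels admissible for the mode $j$ are dense among the regular levels.*

We add three comments.

1. By (2.2) and Weyl's equidistribution theorem, (H2) forces $\Lambda_j/\pi\in\mathbb Q$. Admissible levels are therefore countable. We claim nothing about almost every level. On the other hand, no small amplitude is excluded.
2. The bound $\pi/4$ gives the linearized equation coefficients that are $C^2$ up to the shore. We do not claim that it is optimal.
3. For $j=1$ the function $e$ is monotone [11], so it does not vanish at the endpoints. Both contact points then move by an amount of order $\varepsilon$.

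## 3. Preliminaries

**Notations.** After a translation and a dilation, $h_0=0$ and the rest surface is $z_0(x)=x$. Put $\lambda=\Lambda_j(0)$. Fix $\alpha\in(0,\frac12)$ with $4+\alpha<\pi/\max\theta_\iota$. The index $\iota$ always takes the values $0,1$.

We write $\mathcal C^n=C^{n,\alpha}[0,1]$, and $\mathcal C^n_0$ for the subspace of functions vanishing at both endpoints. The norm and scalar product of $L^2$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Set
$$\mathbb Pf=f-\int_0^1f\,dx,\quad \ell_0=1-x,\quad\ell_1=x,\quad\rho=x(1-x),\quad\sigma=\log\frac x{1-x}.$$
Then $\partial_\sigma=\rho\partial_x$. Let $B^n=\{f:\rho^{1/2}f\in H^n(\mathbb R_\sigma)\}$. Thus $B^0=L^2(0,1)$, and $B^{-1}$ is dual to $B^1$. Hardy's inequalities give
$$H^1_0=\rho B^1,\qquad H^{-1}=\rho^{-1}B^{-1},\qquad\|\rho^{-1}f\|\asymp\|f_x\|_{B^{-1}}\quad(f\in H^1_0).\tag{3.1}$$

**Traces.** Choose a smooth Jordan domain that contains $\Omega_h$ for some $h>0$ and has the bottom of $\Omega_h$ in its boundary. Let $\chi$ map it conformally onto the upper half-plane, with $\chi$ bounded on $\Omega_h$. The map $\chi$ is smooth up to the bottom.

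A *surface* is a curve $z=\chi^{-1}(Z)$, where $Z\in\mathcal C^3$ is close to $\chi(z_0)$ and $Z(0),Z(1)$ are real. Smoothness in $z$ means smoothness in $Z$. A *trace* is a function $W=F\circ z$, where $F$ is holomorphic in the fluid domain, continuous on its closure, and real on the bottom. By reflection and the Plemelj formula, a Hölder function $W$ is a trace if and only if
$$W(0),W(1)\in\mathbb R,\qquad\operatorname{Im}\int_0^1WZ^pZ_x\,dx=0\quad(p=0,1,\dots).\tag{3.2}$$

Let $u$ map the fluid conformally onto the strip $-\pi/2<\operatorname{Im}u<0$, with the surface going to $\mathbb R$. Put $U(\sigma)=u(z(x))$.

**Lemma 3.1.** *(i) $U'\in C^{2,\alpha}(\mathbb R)$ depends smoothly on $z$. At rest, $U'>0$, and near $x=\iota$ the function $U'-\kappa_\iota$ and its derivatives are $O(\rho)$. Here $\kappa_\iota=\pi/(2\theta_\iota)>2$.*

*(ii) Let $n\in\{1,2,3\}$. For real $\psi\in\mathcal C^n_0$ there is a unique trace $W=\mathcal J\psi+i\psi$ whose real part has zero mean. The operator $\mathcal J:\mathcal C_0^n\to\mathcal C^n$ depends smoothly on $z$. At rest, $\mathcal J$ is also bounded for $n=4$, and then $W_x/Z_x$ is a trace.*

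*Proof.* The coordinate $\xi=\log\frac{\chi-Z(0)}{Z(1)-\chi}$ sends the bottom to $\mathbb R$. It sends the surface to the curve $\sigma+\gamma_z(\sigma)$, where
$$\gamma_z=\log\frac{Z(x)-Z(0)}x-\log\frac{Z(1)-Z(x)}{1-x}\in C^{3,\alpha}(\mathbb R)$$
depends smoothly on $z$. At rest the fluid becomes a smooth strip $\Sigma$. Its ends approach half-strips of widths $\theta_\iota$ at the rate $e^{-|\xi|}$.

By the maximum principle, the Green function of $\Sigma$ decays away from the diagonal at every exponential rate below $\pi/\max\theta_\iota$. With local Schauder estimates, this gives the following standard fact (see [15]). Let $0\le\nu<\pi/\max\theta_\iota$ and $n\ge1$. The Dirichlet problem for $\Delta\Psi=\operatorname{div}E$ is uniquely and boundedly solvable in $e^{-\nu\langle\xi\rangle}C^{n,\alpha}$, for boundary data in that class and $E\in e^{-\nu\langle\xi\rangle}C^{n-1,\alpha}$.

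Extend $\gamma_z-\gamma_{z_0}$ to $\Sigma$ by a bounded linear extension operator, with value zero on the bottom. Adding the identity gives a diffeomorphism onto the perturbed strip. The Laplace equation becomes $\operatorname{div}(A_z\nabla\Psi)=0$, where $A_z\in C^{2,\alpha}$ is smooth in $z$ and $A_{z_0}=I$. A Neumann series solves it for $n\le3$, smoothly in $z$.

(i) The function $\operatorname{Im}u$ solves the Dirichlet problem with constant data on each side, and $U'$ is its conormal derivative. Take $\nu=0$. At rest, positivity follows from Hopf's lemma. For the asymptotics, apply the case $\nu=1$ to $\operatorname{Im}u+\pi/2-\kappa\operatorname{Im}\xi$, where $\kappa$ is smooth and equals $\kappa_\iota$ on the two ends.

(ii) Choose a real polynomial $P$ such that $\operatorname{Im}P(Z)$ and $\psi$ have the same derivatives up to order $n$ at both endpoints. This is a triangular system for the numbers $P^{(p)}(Z(\iota))$, $1\le p\le n$. Its diagonal entries $\operatorname{Im}(Z_x(\iota)^p)$ are nonzero because $4\theta_\iota<\pi$. Hermite interpolation gives $P$, smoothly in $z$.

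The functions of $\mathcal C^n$ that vanish to order $n$ at both ends form the space $\rho^{n+\alpha}C^{n,\alpha}(\mathbb R_\sigma)$. Solve the Dirichlet problem with $\nu=n+\alpha$, with datum $\psi-\operatorname{Im}P(Z)$ on the surface and zero on the bottom. The conjugate function has gradient in the corresponding weighted class. Its restriction to the surface is therefore in $\mathcal C^n$, and is constant to order $n$ at each end. Adding $\operatorname{Re}P(Z)$ and a constant gives $\mathcal J\psi$. Uniqueness follows from the maximum principle.

Finally, $W_x/Z_x=P'(Z)$ is real at the endpoints, and an integration by parts gives (3.2) for $W_x/Z_x$. ∎

**Properties of the Dirichlet–Neumann operator.** Fourier analysis in the strip shows that a trace $\phi+i\psi$ satisfies $\psi=\mathcal H\phi$, where $\mathcal H=i\tanh(\pi D_u/2)$. Equivalently,
$$\mathcal H\phi(\sigma)=\frac1\pi\,\mathrm{p.v.}\!\int\partial_{\sigma'}\log\Big|\tanh\frac{U(\sigma)-U(\sigma')}2\Big|\,\phi(\sigma')\,d\sigma'.\tag{3.3}$$
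With adjoints taken in $L^2(0,1)$, put
$$N=-\partial_x\mathcal H=\mathcal H^*\partial_x,\qquad\mathcal G=\mathcal H\mathcal H^*-1.$$
The two expressions for $N$ agree because $\mathcal H$ is skew-adjoint for $du$ and commutes with $\partial_u$. The operator $N$ is the Dirichlet–Neumann operator, with the flux measured per unit $dx$. A subscript $0$ refers to $z=z_0$.

**Lemma 3.2.** *The following operators are bounded and depend smoothly on $z$.*

*(i) $\mathcal H-\mathcal H_0:B^{-1}\to B^1$, and $w\mathcal Gw^{-1}:B^{n-2}\to B^n$ for $n=0,1$ and $w\in\{1,\ell_0,\ell_1,\rho\}$.*

*(ii) $\mathcal H:L^2\to L^2$, $B^1\to B^1$ and $H^1\to H^1_0$. In each case $\mathcal H$ is onto and its kernel is the constants. The operator $N$ is self-adjoint with domain $H^1$.*

*(iii) $[\mathcal H,m]:H^{-1}\to L^2$ and $L^2\to H^1_0$, for $m\in C^2[0,1]$. The norms are at most $C\|m_x\|_{C^1}$.*

*Proof.* Let $T=i\tanh(\pi D_\sigma/4)$, which is (3.3) for $U=2\sigma$. Put $r=\sigma-\sigma'$ and $Q=(U(\sigma)-U(\sigma'))/r$. The kernel of $\mathcal H-T$ is
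$$\frac1\pi\,\partial_{\sigma'}\log\frac{\tanh(Qr/2)}{\tanh r}.$$
The function $Q$ is in $C^{2,\alpha}(\mathbb R^2)$. It has a positive lower bound, and it is at least a constant larger than $2$ for large $|r|$. Differentiating $rQ$ three times shows that $r\,\partial^3Q$ is Hölder and vanishes on the diagonal. Hence $\partial^3Q=O(|r|^{\alpha-1})$.

The kernel is thus $C^1$, and its derivatives of order at most two are $O((1+|r|^{\alpha-1})e^{-2|r|})$. Its derivatives with respect to $U'$, and hence to $z$, obey the same bounds.

Let $w=x^a(1-x)^{a'}$ with $|a|,|a'|\le3/2$. Then $w(\sigma)/w(\sigma')\le e^{3|r|/2}$, and $wTw^{-1}-T$ has a smooth, exponentially decaying kernel. Schur's test gives
$$w\mathcal Hw^{-1}=T+R_w,\qquad R_w:H^{n-2}(\mathbb R)\to H^n(\mathbb R),\quad n=0,1,2.\tag{3.4}$$

(i) The first claim follows from (3.4). For the second, conjugate by $\rho^{1/2}$. Then $w\mathcal Gw^{-1}$ becomes $(T+R_{\rho^{1/2}w})(T+R_{\rho^{1/2}/w})^t-1$, where the transpose refers to $d\sigma$. The operator $TT^t-1=-\operatorname{sech}^2(\pi D/4)$ is smoothing.

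(ii) By (3.4), $\mathcal H$ is bounded on $L^2$, $B^1$ and $\ell_\iota B^1$. Also $\mathcal H1=0$. For $\phi\in H^1$ we have $\phi-\phi(0)\in xB^1$ and $\phi-\phi(1)\in(1-x)B^1$. Hence $\mathcal H\phi\in\rho B^1$.

An inverse modulo constants is $-i\coth(\pi D_u/2)$. This is the convolution with $\pi^{-1}(\coth u-\operatorname{sgn}u)$ plus $\frac2\pi\int_0^u$. The convolution is bounded on $L^2$, $B^1$ and $\rho B^1$. By Hardy's inequalities, the primitive maps $L^2\to B^1$ and $H_0^1\to H^1$. The inversion identities extend from test functions by density.

Finally, $v$ is in the domain of the adjoint of $\mathcal H^*\partial_x$ exactly when $\mathcal Hv\in H^1_0$, that is, when $v\in H^1$.

(iii) Write $m(\sigma)-m(\sigma')$ as $r$ times an average of $\rho m_x$. The kernel of the commutator and its first derivatives are then bounded by
$$C\|m_x\|_{C^1}(1+|r|)e^{-|r|}\min\{\rho(\sigma),\rho(\sigma')\}.$$
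Apply Schur's test and (3.1). ∎

We keep the notation $\mathcal J$ for the inverse of $\mathcal H$ with values of zero mean. On functions of zero mean, $N^{-1}f=-\mathcal J\int_0^xf$. This operator maps $L^2\to H^1\subset\mathcal C^0$ and $\mathcal C^{n-1}\to\mathcal C^n$ for $n\le3$, and also for $n=4$ at rest. In particular $e\in\mathcal C^4$.

## 4. Bifurcation analysis

### 4.1 An equation for the elevation

We call $v\in\mathcal C^3$ a *velocity* for $z$ if $\bar v/\chi'(z)$ is a trace. In that case $\int_0^x\bar vz_x$ is the trace of a complex potential. Moreover $\chi'(z)v$ is real at the endpoints, and the flux $\int v\cdot iz_x\,dx$ is zero. Thus velocities keep the endpoints on the bottom and preserve the area.

**Lemma 4.1.** *For real $f\in\mathcal C^3$ of zero mean there is a unique velocity $v=\mathcal R(z)f$ with $\mathbb P\operatorname{Im}v=f$. The operator $\mathcal R(z)$ is smooth in $z$, and $\mathcal R(z_0)f=\partial_xN_0^{-1}f+if$.*

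*Proof.* Velocities are parametrized by $\bar v=\chi'(z)(c+\mathcal J\psi+i\psi)$, with $(c,\psi)\in\mathbb R\times\mathcal C^3_0$. By Lemma 3.1 and a Neumann series, it suffices to prove bijectivity at rest.

At rest every velocity has the form $\bar v=W_x$ for a trace $W$. So $\operatorname{Im}v=-\operatorname{Im}W_x$ has zero mean and determines $v$. Conversely, apply Lemma 3.1(ii) with $n=4$ to $\psi=-\int_0^xf$. ∎

We rescale time so that the period is $2\pi$. Gravity becomes $g=\mathsf g/\omega^2$. The unknown is a small function $y(t,x)$, even and periodic in $t$, with zero mean in $x$. Define $z=z(y,h)$ by
$$z_t=\mathcal R(z)y_t .\tag{4.1}$$
The initial value $z(0)$ is the image of $z^h$ under the time-one flow of the vector field $z\mapsto\mathcal R(z)y(0)$.

Then $\mathbb P\operatorname{Im}z=y$, and the area is that of $\Omega_h$. By uniqueness for (4.1), $z$ is even about $t=0$ and about $t=\pi$. Hence $z$ is periodic.

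Define $m$ and $\bar m$ by
$$\frac1m=\frac{(z_{tt}+ig)\cdot iz_x}{|z_x|^2},\qquad\bar m(x)=\Big(\frac1{2\pi}\int_{\mathbb T}m^{-1/2}dt\Big)^{-2}.\tag{4.2}$$
We determine $g=g(y,h)$, by the implicit function theorem, from the constraint
$$\int_0^1\bar m\,dx=\lambda.\tag{4.3}$$
For $y=0$ this gives $m=\lambda$ and $g=L(h)/\lambda$. Finally put
$$\mathcal F(y,h)=\mathbb P\int_0^x(z_{tt}+ig)\cdot z_x\,dx=\mathbb P\Big(\varphi_t-\tfrac12|z_t|^2+g\operatorname{Im}z\Big),\qquad\varphi=\int_0^xz_t\cdot z_x\,dx .$$
Here $\varphi$ is the surface value of the potential $\Phi$, and $\Phi_t=\varphi_t-|z_t|^2$ on the surface. Thus $\mathcal F=0$ is the last equation of (2.1). The other equations hold by construction.

Let $\|\cdot\|_s$ be the norm of $C^s(\mathbb T;\mathcal C^3)$. For quantities that contain an $x$-derivative, such as $m$, it is the norm of $C^s(\mathbb T;\mathcal C^2)$. Differentiating (4.1) in $t$ and interpolating gives, for $s\ge1$,
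$$\|z-z_0\|_s\le C(|h|+\|y\|_s),\qquad\|D_yz\,\hat y\|_s\le C(\|\hat y\|_s+\|y\|_s\|\hat y\|_1).\tag{4.4}$$
The higher derivatives in $(y,h)$ satisfy the analogous tame bounds. So do $m$ and $\mathcal F$, with a loss of two time derivatives. The spatial regularity stays fixed throughout.

### 4.2 Linearized equation

For a variation $\hat y$ put
$$w=D_yz\,\hat y,\qquad n=w\cdot iz_x,\qquad\phi=D_y\varphi\,\hat y-z_t\cdot w.$$

**Lemma 4.2.** *We have $N\phi=n_t$, $\int_0^1n\,dx=0$, and*
$$D_y\mathcal F\,\hat y=\mathbb P\big(\phi_t+(z_{tt}+ig)\cdot w\big)+(D_yg\,\hat y)\,y.\tag{4.5}$$

*Proof.* Formula (4.5) follows by differentiation. The integral of $n$ is the variation of the area, which is zero.

Let $W=\int_0^x\bar z_tz_x$, and let a dot denote the variation. Differentiate (3.2) and integrate by parts; the boundary terms are real. This shows that $\dot W-W_x\dot Z/Z_x=\dot W-\bar z_tw$ is a trace. Its real part is $\phi$. The $x$-derivative of its imaginary part is $\operatorname{Im}(\bar w_tz_x-\bar z_{tx}w)=-n_t$. ∎

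### 4.3 Kernel and transversality

Put $\mathbf c=e\cos t$ and $\mathbf s=e\sin t$, with $e$ normalized so that both have norm one in $L^2(\mathbb T\times(0,1))$. By Lemma 4.2,
$$D_y\mathcal F(0,h)=L(h)\big(\partial_t^2N(z^h)^{-1}+\lambda^{-1}\big).$$
The eigenvalues of $N(z^h)$ are the $\Lambda_k(h)$. So $D_y\mathcal F(0,0)$ is symmetric and annihilates $\mathbf c$. By first-order perturbation theory and (H1),
$$\mathbf a:=\partial_hD_y\mathcal F(0,0)\mathbf c\quad\text{satisfies}\quad\langle\mathbf a,\mathbf c\rangle=\Lambda_j'(0)/\lambda^2\neq0.\tag{4.6}$$

## 5. Uniform estimates at rest

Fix $\mu_0>0$. For $\mu\ge\mu_0$ define
$$\|f\|_{\mathcal Y_\mu}=\inf_{f=f_1+f_2}\big(\|f_1\|+\mu^{-1/2}\|f_2\|_{B^1}\big),$$
$$\|\phi\|_{\mathcal X_\mu}=\|\phi\|+\mu^{1/2}\|\phi\|_{B^{-1}}+\mu^{-1/2}\|\phi_x\|_{B^{-1}}.$$
The sum of the first two terms in $\|\phi\|_{\mathcal X_\mu}$ is equivalent to the dual norm $\|\phi\|_{\mathcal Y_\mu^*}$. Note also that $\|f\|\le C\mu^{1/2}\|f\|_{\mathcal Y_\mu}$. Constants in this section do not depend on $\mu$.

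**Lemma 5.1.** *For $\phi\in H^1$,*
$$\|\phi\|_{\mathcal X_\mu}\le C\big(\|(N_0-\mu)\phi\|_{\mathcal Y_\mu}+\|\phi\|\big).\tag{5.1}$$
*If $\mu$ is at distance at least $\gamma$ from the spectrum, then $(N_0-\mu)^{-1}:\mathcal Y_\mu\to\mathcal X_\mu$ has norm at most $C(\gamma)$. The same holds for the reduced resolvent at a simple eigenvalue $\mu$ that is at distance at least $\gamma$ from the others.*

*Proof. Step 1: the wedge.* On $(0,\infty)$, let $\mathcal H_\infty$ be given by (3.3) with $\sigma=\log x$ and $U=\kappa_0\log x$. The operator $-\partial_x\mathcal H_\infty$ is symmetric and nonnegative on $H^1$ functions of bounded support. Let $N_\infty$ be its Friedrichs extension.

Let $A=x\partial_x+\frac12$, which generates the unitary dilations. Then $e^{-sA}N_\infty e^{sA}=e^sN_\infty$. Put $R=(N_\infty-\zeta)^{-1}$ and $F(\zeta)=\langle Rf,f\rangle$, where $\zeta=\mu+i\eta$ and $0<\eta\le\mu$. We have
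$$\langle Re^{sA}f,e^{sA}f\rangle=e^{-s}F(e^{-s}\zeta).$$
Differentiate at $s=0$ and use $\|Rf\|^2=\operatorname{Im}F/\eta$:
$$|(\zeta F)'|\le2\|Af\|\,\|Rf\|\le2\|Af\|\,|\zeta F|^{1/2}(\mu\eta)^{-1/2}.$$
At $\eta=\mu$ we have $|\zeta F|\le\sqrt2\|f\|^2$. Integration in $\eta$ gives
$$|F|\le C\mu^{-1}(\|f\|+\|xf_x\|)^2.$$
Take $\eta=\mu_0$, and define $B^1$ on the half-line by the norm on the right. By polarization and duality, $R$ has norm $O(\mu^{-1})$ from $B^1$ to $B^{-1}$. It has norm $O(\mu^{-1/2})$ from $B^1$ to $L^2$ and from $L^2$ to $B^{-1}$. Hence $R:\mathcal Y_\mu\to\mathcal Y_\mu^*$ is uniformly bounded.

*Step 2: localization.* Choose a smooth cutoff $\chi_1$ supported in $[0,2/3]$, with $\chi_1(x)+\chi_1(1-x)=1$. Choose $\chi_2$ supported in $[0,3/4]$ and equal to one near $[0,2/3]$. We claim that
$$N_\infty\chi_1-\chi_1N_0=\chi_2(N_\infty-N_0)\chi_1+(1-\chi_2)N_\infty\chi_1+\chi_2[N_0,\chi_1]$$
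is bounded in $L^2$. The last term is bounded by Lemma 3.2(iii). The middle term has a nonsingular decaying kernel.

For the first term, use the variable $\log x$ and put $r=\log(x/x')$. By Lemma 3.1(i), the difference quotient $Q$ of $U$ is $\kappa_0+O(x+x')$, with the same bound for the derivatives of $Q-\kappa_0$. So the kernel of $\mathcal H_\infty-\mathcal H_0$ and its first derivatives are $O((x+x')e^{-2|r|})$. After applying $\partial_x$, the kernel is $O(e^{-|r|})$. Schur's test proves the claim.

Apply Step 1 to $\chi_1\phi$, and argue likewise at the other corner. This bounds $\|\phi\|_{\mathcal Y_\mu^*}$ by the right side of (5.1). Since $\phi_x=\mathcal J^*N_0\phi$, we also have
$$\|\phi_x\|_{B^{-1}}\le C\|N_0\phi\|_{B^{-1}}\le C\big(\mu\|\phi\|_{B^{-1}}+\|(N_0-\mu)\phi\|\big).$$
This proves (5.1).

*Step 3: the resolvent.* The resolvent is bounded on $L^2$, hence from $L^2$ to $\mathcal Y_\mu^*$ by (5.1). By duality it is bounded from $\mathcal Y_\mu$ to $L^2$. Apply (5.1) again. The same argument works for the reduced resolvent, because (5.1) bounds the normalized eigenfunction in $\mathcal X_\mu$. ∎

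For $W\in H^1$ write $W^\partial=\ell_0W(0)+\ell_1W(1)$. Let $\pi_1$ be the orthogonal projection onto $e$, and let $\pi_l=0$ for $l\ge2$.

**Lemma 5.2.** *Let $l\ge1$ and $\mu=\lambda l^2$. For complex $F\in L^2$ and $\beta_0,\beta_1\in\mathbb R$, the problem*
$$iW_x-\mu W+i\mathcal G_0\partial_x\operatorname{Re}W+(1+i\mathcal H_0)\pi_l\operatorname{Re}W=F,\qquad\operatorname{Im}W(\iota)=\beta_\iota,$$
*has a unique solution in $H^1$. Uniformly in $l$,*
$$\|W\|+|W(0)|+|W(1)|+l^{-1}\|\rho^{-1}(W-W^\partial)\|\le C\big(\|F\|_{\mathcal Y_\mu}+|\beta_0|+|\beta_1|\big).$$

*Proof.* The function $E=(1-x)e^{-\mu x}$ satisfies $\|E\|_{B^1}\le C\mu^{-1/2}$ and
$$\|E_x\|_{B^1}+\|\rho^{-1}(E-\ell_0)\|\le C\mu^{1/2}.$$
Subtracting $i\beta_0E(x)+i\beta_1E(1-x)$ from $W$ reduces us to $\beta_\iota=0$.

Write $F=f_1+if_2$ and $W=\phi+i\mathcal H_0\tilde\phi$. The additive constant in $\tilde\phi$ is free. Since $(1+\mathcal G_0)\partial_x=\mathcal H_0N_0$, a unique choice of that constant turns the problem into
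$$N_0\tilde\phi-\mu\phi+\pi_l\phi=f_1,\qquad N_0\phi-\mu\tilde\phi+\pi_l\phi=\mathcal J_0f_2.$$
Equivalently,
$$(N_0+\mu)(\phi-\tilde\phi)=\mathcal J_0f_2-f_1,\qquad(N_0-\mu+\pi_l)(\phi+\tilde\phi)=\mathcal J_0f_2+f_1-\pi_l(\phi-\tilde\phi).$$
Since $N_0\ge0$, the first equation gives $\mu\|\phi-\tilde\phi\|+\|(\phi-\tilde\phi)_x\|\le C\|F\|$. The second is solved by Lemma 5.1 and (H2) for $l\ge2$, and by (H1) for $l=1$. Thus $\phi$ and $\tilde\phi$ are bounded in $\mathcal X_\mu$ by $C\|F\|_{\mathcal Y_\mu}$.

The identity $\phi(0)=-\langle\phi_x,E\rangle-\langle\phi,E_x\rangle$ and its mirror image bound the endpoint values. For the last term use (3.1) and $\partial_x\mathcal H_0\tilde\phi=-\mathcal H_0^*\tilde\phi_x$. ∎

## 6. Reduction to constant coefficients

Let $z(t)$ be a family of surfaces and let $m(t)\in\mathcal C^2$. Assume that both are smooth, even and periodic in $t$, and that (4.3) holds. Put
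$$\mathcal M=\partial_tm\partial_t,\quad\mathcal L=\mathcal M+N(z(t)),\quad\Pi=\langle\cdot,\mathbf s\rangle\mathbf s,\quad|z,m|_s=\|z-z_0\|_s+\|m-\lambda\|_s.$$
Weak solutions are defined by testing against $C^\infty(\mathbb T;H^1)$.

**Proposition 6.1.** *For each integer $s\ge0$ there are $\delta,C>0$ with the following property. Suppose $|z,m|_{10}\le\delta$. For every $f\in H^s(\mathbb T;L^2)$ that is odd in $t$, the equation $(\mathcal L+\Pi)\phi=f$ has a unique odd weak solution in $L^2(\mathbb T;L^2)$, and*
$$\|\phi\|_{H^sL^2}\le C\big(\|f\|_{H^sL^2}+|z,m|_{s+10}\|f\|_{L^2L^2}\big).\tag{6.1}$$

The proof occupies this section.

### 6.1 Changes of variables

First replace the label $x$ by $\lambda^{-1}\int_0^x\bar m$. By (4.3) this is a diffeomorphism of $[0,1]$. It is independent of $t$ and is $O(\delta)$-close to the identity in $\mathcal C^3$. The functions $m$, $f$, $N\phi$ and $\mathbf s$ transform as densities. We may therefore assume
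$$\bar m\equiv\lambda,$$
provided that $\Pi$ is replaced by $\tilde\Pi=\langle\cdot,\tilde e\sin t\rangle\,\tilde e\sin t$, where $\|\tilde e-e\|\le C\delta$.

Next define
$$\tau=\int_0^t\sqrt{\lambda/m}\,dt,\qquad p=\tau_t^{1/2}\exp\Big(-\frac i{2\lambda}\int_0^t\tau_x\tau_t\,dt\Big),\qquad\mathcal TV(t,x)=p\,V(\tau(t,x),x).$$
The function $\tau-t$ is odd and periodic. Hence $p$ is even and periodic, and $\mathcal T$ preserves oddness. One checks that
$$m\tau_t^2=\lambda,\qquad ip\tau_x+2mp_t\tau_t+p(m\tau_t)_t=0.$$
It follows that
$$(i\partial_x+\mathcal M)\mathcal T=\mathcal T(i\partial_x+\lambda\partial_t^2+q),\qquad q(\tau,x)=p^{-1}(i\partial_x+\mathcal M)p.\tag{6.2}$$
The potential $q$ involves at most two $x$-derivatives of $m$, and it vanishes if $m=\lambda$.

### 6.2 Norms

Put $\Theta=1+\delta^{-1}|z,m|_{s+10}$. We use three weights:
$$\varpi(l)=\langle l\rangle^{-2},\qquad\varpi(l)=1,\qquad\varpi(l)=1+\Theta^{-1}|l|^s.$$
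For each of them, and for a Hilbert space $E$, let $\mathsf H^rE$ be the space of $E$-valued distributions on $\mathbb T$ with squared norm $\sum_l\langle l\rangle^{2r}\varpi(l)^2\|u_l\|_E^2$. We only use $|r|\le2$. The bounds below hold for all three weights, with constants independent of $\delta$ and $\Theta$.

By Young's inequality, an operator-valued function $A(t)$ acts on $\mathsf H^r$ with norm at most $C(\|A\|_{C^6}+\Theta^{-1}\|A\|_{C^{s+6}})$. So the operators of Lemma 3.2, evaluated along $(z(t),m(t))$, are bounded. Those that vanish at rest are $O(\delta)$, and so is multiplication by $q$.

For fixed $x$ and $n\ge0$, the chain rule and interpolation give
$$\|u\circ\tau\|_{H^n}\le C\big(\|u\|_{H^n}+\|\tau-t\|_{C^{n+2}}\|u\|_{H^{-1}}\big).$$
By duality, composition is also bounded on $H^n$ for $-3\le n<0$. Hence $\mathcal T(x)^{\pm1}$ is bounded on $\mathsf H^r$ for $|r|\le1$. Differentiating in $x$, or along the segment from $(t,1)$ to $(\tau,p)$, we get
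$$\partial_x\mathcal T^{\pm1},\ \ \mathcal T^{\pm1}-1:\ \mathsf H^r\to\mathsf H^{r-1}\ \text{ are }O(\delta),\qquad r=0,1.\tag{6.3}$$

From now on the unknowns are odd in $t$. Let $\mathcal Y=\mathsf H^0L^2+\mathsf H^{-1}B^1$. Let $\mathcal X$ be the space of functions $W=\ell_0W(0)+\ell_1W(1)+W^\circ$ with norm
$$\|W\|_{\mathcal X}=\|W\|_{\mathsf H^0L^2}+\sum_\iota\|W(\iota)\|_{\mathsf H^0}+\|\rho^{-1}W^\circ\|_{\mathsf H^{-1}L^2}.$$
Write $\mathcal T_\iota=\mathcal T(\iota)$. By (6.3),
$$\rho^{-1}\ell_\iota\,(\mathcal T^{\pm1}-\mathcal T_\iota^{\pm1}):\mathsf H^r\to\mathsf H^{r-1}\ \text{ is }O(\delta)\text{ uniformly in }x,\quad r=0,1.\tag{6.4}$$
In particular $\mathcal T^{\pm1}$ is bounded on $\mathcal X$. Also,
$$\|W_x\|_{\mathsf H^{-1}B^{-1}}+\|W_x\|_{\mathsf H^0H^{-1}}\le C\|W\|_{\mathcal X}.\tag{6.5}$$

### 6.3 A complex equation

Let $\phi$ be a weak solution with $f\in L^2L^2$, and put $\psi=\mathcal H\phi$. The weak formulation says that $\psi\in H^{-2}(\mathbb T;H^1_0)$ and
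$$\mathcal M\phi-\psi_x+\tilde\Pi\phi=f.\tag{6.6}$$
By Lemma 3.2(ii), $W=\phi+i\psi$ belongs to $H^{-2}(\mathbb T;H^1)$. Thus $W\in\mathcal X$ for the first weight. Apply $1+i\mathcal H$ to (6.6), and use $-\mathcal H\psi_x=(1+\mathcal G)\phi_x$:
$$(i\partial_x+\mathcal M)W+i\mathcal G\phi_x+(1+i\mathcal H)\tilde\Pi\phi=(1+i\mathcal H)f-i[\mathcal H,\mathcal M]\phi.\tag{6.7}$$

On odd functions, $\mathcal M$ is a small perturbation of the isomorphism $\lambda\partial_t^2$. This holds both from $\mathsf H^1B^{-1}$ to $\mathsf H^{-1}B^{-1}$ and from $\mathsf H^2H^{-1}$ to $\mathsf H^0H^{-1}$. For arbitrary $W\in\mathcal X$ define
$$\phi^\sharp=\mathcal M^{-1}(\operatorname{Im}W_x-\tilde\Pi\operatorname{Re}W+f).$$
By (6.5),
$$\|\phi^\sharp\|_{\mathsf H^1B^{-1}}+\|\phi^\sharp\|_{\mathsf H^2H^{-1}}\le C\big(\|W\|_{\mathcal X}+\|f\|_{\mathsf H^0L^2}\big).\tag{6.8}$$
For our solution, $\phi^\sharp=\phi$ by (6.6).

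Put $V=\mathcal T^{-1}W$. By (6.2) and (6.7),
$$(i\partial_x+\lambda\partial_t^2)V+i\mathcal G_0\partial_x\operatorname{Re}V+(1+i\mathcal H_0)\Pi\operatorname{Re}V=\mathcal T^{-1}(1+i\mathcal H)f-E_0-i\sum_{k=1}^4E_k,\tag{6.9}$$
where
$$
\begin{aligned}
E_0&=qV+\mathcal T^{-1}(1+i\mathcal H)\tilde\Pi\operatorname{Re}W-(1+i\mathcal H_0)\Pi\operatorname{Re}V,\\
E_1&=\mathcal T^{-1}\big(\partial_t[\mathcal H,m]\partial_t-\mathcal H_tm\partial_t-\partial_tm\mathcal H_t\big)\phi^\sharp,\\
E_2&=\textstyle\sum_\iota\ell_\iota(\mathcal T^{-1}-\mathcal T_\iota^{-1})\,\mathcal G\partial_x\phi^\sharp,\\
E_3&=\textstyle\sum_\iota\ell_\iota\big(\mathcal T_\iota^{-1}\mathcal G\operatorname{Re}-\,\mathcal G_0\operatorname{Re}\mathcal T_\iota^{-1}\big)W_x,\\
E_4&=\textstyle\sum_\iota\ell_\iota\,\mathcal G_0\partial_x\operatorname{Re}(\mathcal T_\iota^{-1}-\mathcal T^{-1})W.
\end{aligned}
$$
Indeed, the bracket in $E_1$ is $[\mathcal H,\mathcal M]$, and $E_2+E_3+E_4=\mathcal T^{-1}\mathcal G\phi_x-\mathcal G_0\partial_x\operatorname{Re}V$.

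Write $\mathcal T_\iota=p_\iota C_\iota$, where $C_\iota$ is composition with $\tau(\cdot,\iota)$. Since $W(\iota)$ is real,
$$\operatorname{Im}V(\iota)=\beta_\iota:=C_\iota^{-1}\operatorname{Im}\big((p_\iota^{-1}-1)W(\iota)\big).\tag{6.10}$$

**Lemma 6.2.** *Regard $E_k$ and $\beta_\iota$ as real-linear functions of an arbitrary pair $(V,f)$, with $W=\mathcal TV$. For each of the three weights,*
$$\sum_k\|E_k\|_{\mathcal Y}+\sum_\iota\|\beta_\iota\|_{\mathsf H^0}\le C\delta\big(\|V\|_{\mathcal X}+\|f\|_{\mathsf H^0L^2}\big).$$

*Proof.* The bound for $\beta_\iota$ is immediate. For $E_0$ use (6.3), and recall that $\Pi$ and $\tilde\Pi$ only involve the first time harmonic.

By Lemma 3.2, $[\mathcal H,m]:H^{-1}\to L^2$ and $\mathcal H_t:B^{-1}\to L^2$ are $O(\delta)$. With (6.8), this bounds $E_1$ in $\mathsf H^0L^2$.

The operator $\rho\mathcal G\partial_x=(\rho\mathcal G\rho^{-1})\partial_\sigma$ maps $B^{-1}$ to $L^2$. So (6.4) with $r=1$ and (6.8) bound $E_2$ in $\mathsf H^0L^2$.

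The operator $C_\iota$ is real and commutes with $\mathcal G_0$. The bracket in $E_3$ is therefore
$$C_\iota^{-1}\big(p_\iota^{-1}\mathcal G\operatorname{Re}-\,\mathcal G_0\operatorname{Re}\,p_\iota^{-1}\big).$$
This is $O(\delta)$ from $\mathsf H^{-1}B^{-1}$ to $\mathsf H^{-1}B^1$. Now use (6.5).

In $E_4$ consider $\iota=0$; the other term is symmetric. By (6.3), $\operatorname{Re}(\mathcal T_0^{-1}-\mathcal T^{-1})W=xv$ with $\|v\|_{\mathsf H^{-1}L^2}\le C\delta\|W\|_{\mathcal X}$. Then
$$\ell_0\mathcal G_0\partial_x(xv)=(\ell_0\mathcal G_0\ell_0^{-1})(\partial_\sigma+\ell_0)v.$$
Lemma 3.2(i) bounds this in $\mathsf H^{-1}B^1$. ∎

*Proof of Proposition 6.1.* Apply Lemma 5.2 to each coefficient of the sine series in $t$. This gives a bounded solution operator $\mathcal Y\times\mathsf H^0\times\mathsf H^0\to\mathcal X$ for the left sides of (6.9) and (6.10).

The sine coefficients of $V$ lie in $H^1$, so $V$ is given by this operator. Hence $V=K_1V+K_2f$. By Lemma 6.2, for all three weights, $K_1$ is $O(\delta)$ on $\mathcal X$ and $K_2:\mathsf H^0L^2\to\mathcal X$ is bounded.

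For small $\delta$, this equation has a unique solution in the space $\mathcal X$ of each weight for which $f\in\mathsf H^0L^2$. All these spaces are contained in the first one. Therefore
$$\|\phi\|_{\mathsf H^0L^2}\le C\|f\|_{\mathsf H^0L^2}$$
for the second and third weights. This gives uniqueness and (6.1).

In particular $\|v\|_{L^2L^2}\le C\|(\mathcal L+\Pi)v\|_{L^2L^2}$ for odd test functions $v$. The operator is symmetric, so the Hahn–Banach theorem gives a weak solution for every odd $f\in L^2L^2$. ∎

## 7. Inversion of the linearized operator

Put $y=\varepsilon(\mathbf c+v)$ with $\langle v,\mathbf c\rangle=0$. Let $u=(v,h)$ and $\|u\|_s=\|v\|_s+|h|$. Since $\mathcal F(0,h)=0$, we may define
$$G(u)=\varepsilon^{-1}\mathcal F(\varepsilon(\mathbf c+v),h)=\int_0^1D_y\mathcal F(a\varepsilon(\mathbf c+v),h)(\mathbf c+v)\,da.$$
This map inherits the tame bounds of $\mathcal F$, uniformly in $\varepsilon$. Moreover $G(0)=O(\varepsilon)$.

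**Proposition 7.1.** *For every sufficiently large integer $D$ there are $\delta,C>0$ with the following property. For $u$ smooth in $t$ with $\varepsilon+\|u\|_{3D}\le\delta$, there is a linear operator $\mathcal V(u)$ such that, for $0\le s\le31D$,*
$$
\begin{aligned}
\|G(u)\|_s&\le C(\varepsilon+\|u\|_{s+D}),\\
\|\mathcal Vf\|_s&\le C(\|f\|_{s+D}+\|u\|_{s+D}\|f\|_D),\\
\|G'(u)\mathcal Vf-f\|_D&\le C\|G(u)\|_{2D}\|f\|_{2D}.
\end{aligned}\tag{7.1}
$$
*Here $f$ is smooth and even in $t$, with zero mean in $x$. Moreover $G'$ and $G''$ are uniformly bounded from the norm $\|\cdot\|_{2D}$ to the norm $\|\cdot\|_D$.*

*Proof.* The claims about $G$, $G'$ and $G''$ follow from Section 4.1. We construct $\mathcal V$.

Call an operator *tame* if it satisfies the second bound in (7.1). The loss $D$ must be independent of $s$, while the smallness of $\varepsilon+\|u\|_D$ may depend on the finite range of $s$ considered. Compositions of tame operators are tame. Call $K$ *small* if, in the same sense,
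$$\|Kf\|_s\le C(\varepsilon+\|u\|_{s+D})\|f\|_D.$$
If $K$ is small, a Neumann series in $\|\cdot\|_D$ shows that $(1+K)^{-1}$ is tame.

*Step 1.* By Proposition 6.1, solve $(\mathcal L+\Pi)\phi^f=\partial_t(mf)$. Then
$$\mathbb P\phi^f=N^{-1}\big(\partial_t(mf)-\Pi\phi^f-\mathcal M\phi^f\big).$$
Using this identity four times raises the spatial regularity from $L^2$ to $H^1$, $\mathcal C^1$, $\mathcal C^2$ and $\mathcal C^3$. Each use costs two time derivatives. So $f\mapsto\phi^f$ is tame.

Put $n^f=m(f-\phi^f_t)$. Then $n^f_t=N\phi^f+\Pi\phi^f$, and $\nu=\int_0^1n^fdx$ is independent of $t$.

*Step 2.* In the notation of Lemma 4.2, consider the operator
$$\mathcal E\hat y=\mathbb P\big((z_{tt}+ig)\cdot w\big)=g\hat y+\mathbb P(z_{tt}\cdot w).$$
By (4.4), $\|z_{tt}\cdot w\|_s\le C(\|y\|_3\|\hat y\|_s+\|y\|_{s+2}\|\hat y\|_1)$ for $s\ge1$. A Neumann series gives a tame inverse of $\mathcal E$. Define
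$$\mathcal V_0f=\hat y=\mathcal E^{-1}\mathbb P(f-\phi_t^f),$$
and let $w,n,\phi$ correspond to this $\hat y$.

Decomposing $z_{tt}+ig$ into normal and tangential parts gives
$$(z_{tt}+ig)\cdot w=\frac nm+\varrho,\qquad\varrho=\mathcal F_x\,\frac{w\cdot z_x}{|z_x|^2}.$$
Thus $(n-n^f)/m+\varrho$ depends only on $t$. Put $\tilde m=m/\int_0^1m\,dx$. Since $\int n\,dx=0$,
$$n-n^f=\tilde m\Big(\int_0^1m\varrho\,dx-\nu\Big)-m\varrho.$$
Also $N(\phi-\phi^f)=\partial_t(n-n^f)+\Pi\phi^f$. Therefore (4.5) becomes
$$D_y\mathcal F\,\mathcal V_0f=f+\partial_tN^{-1}\Pi\phi^f-\nu\,\partial_tN^{-1}\tilde m_t+(D_yg\,\hat y)\,y+Qf,\tag{7.2}$$
where
$$Qf=\partial_tN^{-1}\partial_t\Big(\tilde m\int_0^1m\varrho\,dx-m\varrho\Big).$$
The term $Qf$ is bilinear in $\mathcal F=\varepsilon G$ and $w$. For large $D$ it satisfies the third bound in (7.1).

The third and fourth terms on the right of (7.2) are small, because $\tilde m_t$ and $y$ vanish at rest. For the second term, testing the equation of Step 1 with $\mathbf s$ gives
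$$\langle\phi^f,\mathbf s\rangle=-\langle mf,\mathbf c\rangle-\langle\phi^f,\mathcal L\mathbf s\rangle.$$
At rest, $m=\lambda$, $\mathcal L\mathbf s=0$ and $\partial_tN^{-1}\mathbf s=\mathbf c/\lambda$. Hence, with $K$ small,
$$D_y\mathcal F\,\mathcal V_0f=f-\langle f,\mathbf c\rangle\mathbf c+Kf+Qf.$$

*Step 3.* Using (4.6), put $\hat h=\langle f,\mathbf c\rangle/\langle\mathbf a,\mathbf c\rangle$. Let $\hat v$ be the component of $\mathcal V_0(f-\hat h\mathbf a)$ orthogonal to $\mathbf c$, and let $\mathcal V_1f=(\hat v,\hat h)$.

We have $D_vG=D_y\mathcal F$. Both $\partial_hG-\mathbf a$ and $D_y\mathcal F\,\mathbf c$ have $s$-norm at most $C(\varepsilon+\|u\|_{s+D})$. Consequently
$$G'(u)\mathcal V_1f=f+K'f+Q(f-\hat h\mathbf a),$$
with $K'$ small. Take $\mathcal V=\mathcal V_1(1+K')^{-1}$ and enlarge $D$. ∎

## 8. Nash–Moser iteration

Fix $D\ge r$ as in Proposition 7.1. Let $M_{n+1}=M_n^{3/2}$. Let $S_n$ be a smooth even Fourier cutoff in $t$ at frequency $M_n$, acting as the identity on $h$. Starting from $u_0=0$, define
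$$\hat u_n=-\mathcal V(u_n)G(u_n),\qquad u_{n+1}=u_n+S_n\hat u_n.$$
Put $\epsilon=C_0M_0^{14D}\varepsilon$. We choose $C_0$ large, then $M_0$ large, and then $\varepsilon$ so small that $\epsilon\le1$. We claim that
$$\|G(u_n)\|_D\le\epsilon M_n^{-14D},\qquad\varepsilon+\|u_n\|_{31D}\le\epsilon M_n^{5D}.\tag{8.1}$$

This holds for $n=0$. Assume it up to $n$, and write $M=M_n$. By (7.1), $\|G(u_n)\|_{30D}\le C\epsilon M^{5D}$. Interpolation gives
$$\|G(u_n)\|_{4D}\le C\big(M^{3D}\|G(u_n)\|_D+M^{-26D}\|G(u_n)\|_{30D}\big)\le C\epsilon M^{-11D}.$$
The frequencies of $u_n$ are $O(M)$, so $\|u_n\|_{4D}\le CM^D$. Hence
$$\|\hat u_n\|_{3D}\le C\epsilon M^{-11D},\qquad\|\hat u_n\|_{29D}\le C\epsilon M^{5D}.$$
The first bound keeps all iterates in the neighbourhood where Proposition 7.1 applies. The second gives $\varepsilon+\|u_{n+1}\|_{31D}\le C\epsilon M^{7D}$.

By Taylor's formula and (7.1),
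$$\|G(u_{n+1})\|_D\le C\big(\|G(u_n)\|_{2D}^2+\|\hat u_n\|_{2D}^2+\|(1-S_n)\hat u_n\|_{2D}\big)\le C\epsilon M^{-22D}.$$
Since $M_{n+1}^{5D}=M^{15D/2}$ and $M_{n+1}^{-14D}=M^{-21D}$, the claim follows for large $M_0$.

**Proof of Theorem 2.2 concluded.** The sequence converges in $\|\cdot\|_{3D}$ to a zero $u=(v,h)$ of $G$, with $\|u\|_{3D}\le C\varepsilon$. By Section 4.1 this is a solution of (2.1). It remains to prove the expansions.

For $y=\varepsilon\mathbf c$ and $h=0$, the surface $z$ is a function of $\varepsilon\cos t$. Changing the sign of $\varepsilon$ then amounts to a time shift by $\pi$. So $g(\varepsilon\mathbf c,0)$ is even in $\varepsilon$, and $\langle\mathcal F(\varepsilon\mathbf c,0),\mathbf c\rangle$ is odd, hence $O(\varepsilon^3)$. By Section 4.3,
$$0=\langle G(u),\mathbf c\rangle=h\langle\mathbf a,\mathbf c\rangle+O(\varepsilon^2).$$
Thus $h=O(\varepsilon^2)$ and $g=\lambda^{-1}+O(\varepsilon^2)$. The expansion of $z$ follows from Lemma 4.1. ∎

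## 9. The set of admissible levels

Rescale a rest domain to $\{0<x<1,\ -d(x)<Y<0\}$. We regard $\Lambda_k$, $\vartheta$ and $r_k$ as functions of the smooth depth $d$, whose angles lie in $(0,\pi/4)$. Let $e_k$ be the eigenfunctions, with $\|e_k\|=1$, and let $\Phi_k$ be their harmonic extensions. Section 3 and Lemma 5.1 do not use (H1) or (H2), so they apply to every such $d$.

### 9.1 Dependence of the eigenvalues on the bottom

**Lemma 9.1.** *Every $d_*$ has a neighbourhood in $\mathcal C^3_0$ on which, for all large $k$, the eigenvalue $\Lambda_k(d)$ is simple. On that neighbourhood its first two derivatives in $d$, and the norm $\|e_k\|_{\mathcal X_k}$, are bounded independently of $k$.*

*Proof.* The coordinate $\log(\zeta/(1-\zeta))$, with $\zeta=x+iY$, sends the surface to $\mathbb R$. It sends the bottom to the curve
$$\sigma+\log(1-id/x)-\log(1+id/(1-x)).$$
The proof of Lemma 3.1 shows that $U'$ depends smoothly on $d$. By Lemma 3.2(i),
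$$P(d)=N(d)-N(d_*)=(\mathcal H(d)-\mathcal H(d_*))^*\partial_x$$
is a smooth map into the operators from $\mathcal X_\mu$ to $\mathcal Y_\mu$, uniformly in $\mu$.

By (2.2), the gaps at $d_*$ tend to $\pi$. Let $\mu=\Lambda_k(d_*)$, with eigenfunction $e_*$ and reduced resolvent $R$. An eigenpair $(\mu+a,e_*+v)$ with $v\perp e_*$ is obtained from
$$v=-R(P-a)(e_*+v),\qquad a=\langle P(e_*+v),e_*\rangle.$$
By Lemma 5.1 this is a contraction in a small ball of $\mathcal X_\mu\times\mathbb R$. It is smooth in $d$, with bounds independent of $k$.

The same lemma and a Neumann series show that $\mu\pm1$ stays outside the spectrum. By continuity of the eigenvalues, $\mu+a$ is the $k$-th eigenvalue, and it is simple. ∎

It follows from (2.2) and the Arzelà–Ascoli theorem that $r_k\to0$ locally in $C^1$ on every smooth finite-dimensional family of depths.

We also use Hadamard's formula. For a simple eigenvalue and a smooth $\beta$ vanishing at the endpoints,
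$$\partial_a\Lambda_k(d+a\beta)\big|_{a=0}=\int_0^1\beta I_k\,dx,\qquad I_k(x)=|\nabla\Phi_k(x,-d(x))|^2.\tag{9.1}$$
It is obtained by pulling back the Dirichlet integral under the vertical stretch by $1+a\beta/d$ and integrating by parts. This is legitimate because $\nabla\Phi_k$ is continuous up to the corners, by Lemma 3.1(ii). At a multiple eigenvalue, the derivatives of the branches are the eigenvalues of the form $\int\beta\,\nabla\Phi\cdot\nabla\Phi'\,dx$ on the eigenspace [10, Ch. VII].

**Lemma 9.2.** *On a compact subset of a smooth finite-dimensional family of depths, and for all large $k$,*
$$c/k\le\int_0^1\rho^2I_k\,dx\le C/k.$$

*Proof.* On the lower side of the straight strip, $\partial_u\Phi_k$ is the convolution of $\partial_ue_k$ with $\pi^{-1}\operatorname{sech}u$. The bottom point with abscissa $x$ has $\operatorname{Re}u=:U_B(\sigma)=U(\sigma)+O(1)$. At that point $|du/d\zeta|\le C/\rho$. Therefore
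$$\rho I_k^{1/2}\le C\Big|\int\operatorname{sech}\big(U_B(\sigma)-U(\sigma')\big)\,\partial_{\sigma'}e_k\,d\sigma'\Big|.$$
The kernel and its first two $\sigma'$-derivatives are $O(e^{-2|\sigma-\sigma'|})$. Schur's test with the weights $\rho^{\pm1/2}$, together with Lemma 9.1, gives
$$\int\rho^2I_k\le C\|e_k\|_{B^{-1}}^2\le C/k,\qquad\int I_k\le C\|\partial_xe_k\|_{B^{-1}}^2\le Ck.$$
Now take $\beta=d$ in (9.1). Since $r_k\to0$ in $C^1$, the integral $\int dI_k$ converges uniformly to $\pi\,\partial_a\vartheta((1+a)d)|_{a=0}>0$. Hence $\int\rho I_k\ge c$. The lower bound follows from $(\int\rho I_k)^2\le\int I_k\int\rho^2I_k$. ∎

### 9.2 Proof of Theorem 2.3(a)

Fix a compact interval of regular levels, with nonempty interior. Since $b''>0$, we have $\vartheta'(h)>0$ and $d''<0$. Let $\chi_1$ be the cutoff of Lemma 5.1, with $0\le\chi_1\le1$, and put
$$\beta=\chi_1\,\big(d'(0)x-d\big)+(1-\chi_1)\big(d'(1)(x-1)-d\big).$$
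Then $\beta\asymp\rho^2$. The depth $d+\beta$ has the same angles as $d$, and its walls are straight near the corners. So $r_k(d+\beta)=o(1/k)$.

Integrate (9.1) from $d$ to $d+\beta$ and use Lemma 9.2. We obtain constants $c_1,c_2>0$, independent of $h$, such that
$$c_1/k\le-r_k(h)\le c_2/k\qquad\text{for }k\ge k(h).\tag{9.2}$$

Choose an interior level $h_*$ with $\vartheta(h_*)=p/q$ in lowest terms and $q>8c_2/c_1$. Recall that $r_j\to0$ in $C^1$. So for large $j$ there is $h_j=h_*+O(1/j)$ with
$$\Lambda_j(h_j)=\pi(j+p/q).$$
At this level $\Lambda_j$ is simple and $\Lambda_j'>0$. This is (H1). Moreover $r_k(h_j)=r_k(h_*)+o(1/j)$, uniformly for $k\ge j$.

We check (H2) at $h_j$. The case $k<j$ is clear. For $k\ge j$,
$$\frac{l^2\Lambda_j-\Lambda_k}\pi=\Big[l^2j-k+(l^2-1)\frac pq\Big]+r_j-r_k.$$
If the bracket is nonzero, the right side has modulus at least $1/(2q)$ for large $j$.

If the bracket is zero, then $q$ divides $l^2-1$, so $l^2>q$. For large $j$ this gives $k\ge l^2j/2\ge qj/2$. By (9.2),
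$$|r_j-r_k|\ge\frac{c_1}j-\frac{2c_2}{qj}-o(1/j)\ge\frac{c_1}{2j}.$$
Thus $h_j$ is admissible. ∎

### 9.3 Proof of Theorem 2.3(b)

Fix $j$ and a closed interval $I$ with distinct rational endpoints. Let $\mathcal O$ be the open set of bottoms for which all levels in $I$ are regular. Let $\mathcal O_j\subset\mathcal O$ consist of the bottoms with a level admissible for $j$ in the interior of $I$. There are countably many pairs $(I,j)$, so it suffices to show that $\mathcal O_j$ is open and dense in $\mathcal O$.

*Openness.* After a small perturbation of $b$, the function $\Lambda_j$ takes the same value at a nearby level, and (H1) persists. By Lemma 9.1, all eigenvalues move by a uniformly small amount. Hence (H2) persists.

*Density.* We use the following consequence of uniqueness for the Cauchy problem. A nonzero linear combination of the $\Phi_k$, $k\ge1$, cannot have zero tangential derivative on an arc of the bottom. Hence, for independent eigenfunctions of zero mean, $\nabla\Phi\cdot\nabla\Phi'$ does not vanish identically on any arc. Also $|\nabla\Phi|^2$ and $|\nabla\Phi'|^2$ are not proportional. We now perturb $b$ in four steps, each as small as we wish.

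1. Fix a level in the interior of $I$. If $\Lambda_j$ is multiple, choose a compactly supported $\beta$ for which the Hadamard form has a nonzero off-diagonal entry. The eigenvalue splits. After finitely many repetitions $\Lambda_j$ is simple, and it remains simple on a small interval $[h_1,h_2]$ inside $I$.

2. Deform the wall between the heights $h_1$ and $h_2$. This leaves $\Lambda_j(h_1)$ unchanged, and by (9.1) it can change $\Lambda_j(h_2)$. So we may assume that $\Lambda_j$ is not constant. Fix a level at which $\Lambda_j'\ne0$ and $\Lambda_j=\pi p/q$ for some integers $p,q$.

3. Change $\theta_0$, keeping the shore points fixed, so that $\vartheta$ becomes irrational. By (9.1) and the implicit function theorem, an interior deformation keeps $\Lambda_j$ fixed. By (2.2), the $\Lambda_k$ with $k$ large now stay at a positive distance from $\frac\pi q\mathbb Z$. By Lemma 9.1 this survives further small perturbations.

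4. Only finitely many $k$ now satisfy $\Lambda_k=l^2\Lambda_j$ for some $l\ge2$. For such a $k$, choose a compactly supported $\beta$ with $\int\beta I_j=0$ and $\int\beta I_k\neq0$. Move along a smooth curve of bottoms, tangent to $\beta$, on which $\Lambda_j$ is constant. The number of resonant indices decreases. After finitely many repetitions none is left.

The level fixed in step 2 is then admissible. ∎

## References

1. T. Alazard, P. Baldi, *Gravity capillary standing water waves*, Arch. Ration. Mech. Anal. 217 (2015).
2. P. Baldi, M. Berti, E. Haus, R. Montalto, *Time quasi-periodic gravity water waves in finite depth*, Invent. Math. 214 (2018).
3. M. Berti, *Long time dynamics of space periodic water waves*, arXiv:2512.22115.
4. M. Berti, R. Montalto, *Quasi-periodic standing wave solutions of gravity-capillary water waves*, Mem. Amer. Math. Soc. 263 (2020).
5. G. F. Carrier, H. P. Greenspan, *Water waves of finite amplitude on a sloping beach*, J. Fluid Mech. 4 (1958).
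6. T. de Poyferré, *A priori estimates for water waves with emerging bottom*, arXiv:1612.04103.
7. M. G. Crandall, P. H. Rabinowitz, *Bifurcation from simple eigenvalues*, J. Funct. Anal. 8 (1971).
8. O. M. Faltinsen, A. N. Timokha, *Sloshing*, Cambridge University Press, 2009.
9. G. Iooss, P. I. Plotnikov, J. F. Toland, *Standing waves on an infinitely deep perfect fluid under gravity*, Arch. Ration. Mech. Anal. 177 (2005).
10. T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.
11. T. Kulczycki, N. Kuznetsov, *'High spots' theorems for sloshing problems*, Bull. Lond. Math. Soc. 41 (2009).
12. H. Lamb, *Hydrodynamics*, 6th ed., Cambridge University Press, 1932.
13. D. Lannes, *Well-posedness of the water-waves equations*, J. Amer. Math. Soc. 18 (2005).
14. M. Levitin, L. Parnovski, I. Polterovich, D. A. Sher, *Sloshing, Steklov and corners: asymptotics of sloshing eigenvalues*, J. Anal. Math. 146 (2022).
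15. V. G. Maz'ya, B. A. Plamenevskii, *Estimates in $L_p$ and in Hölder classes and the Miranda–Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary*, Math. Nachr. 81 (1978).
16. M. Ming, C. Wang, *Local well-posedness of the capillary-gravity water waves with acute contact angles*, arXiv:2112.14001.
17. E. Mourre, *Absence of singular continuous spectrum for certain self-adjoint operators*, Comm. Math. Phys. 78 (1981).
18. P. I. Plotnikov, *Solvability of the problem of spatial gravitational waves on the surface of an ideal fluid*, Dokl. Akad. Nauk SSSR 251 (1980).
19. P. I. Plotnikov, J. F. Toland, *Nash–Moser theory for standing water waves*, Arch. Ration. Mech. Anal. 159 (2001).
20. W. C. Thacker, *Some exact solutions to the nonlinear shallow-water wave equations*, J. Fluid Mech. 107 (1981).
21. E. Zehnder, *Generalized implicit function theorems with applications to some small divisor problems, I*, Comm. Pure Appl. Math. 28 (1975).
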